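\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Gaussian maxima, regular simplices\\ and the depth of polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf Abstract}. The expected maximum of $n$ independent Gaussian variables has an elementary closed form for $n\le 5$, and none is known for larger $n$. We prove that as a motivic period it has none, and that for $n\geq 4d+6$ it is transcendental over all multiple polylogarithms of depth $\le d$ at algebraic points. We find the corresponding thresholds for the solid angle of the regular Euclidean simplex and for the volume of the regular ideal hyperbolic simplex. Passing from motivic periods to real numbers requires Grothendieck's period conjecture. For Schl\"afli's function, the volume of a regular spherical simplex as a function of its angle, we prove the analogous statement with no hypothesis.

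\medskip
{\bf 1. Three sequences of constants}. Let $X_1,\dots,X_n$ be jointly Gaussian standard variables with all correlations equal to $\rho$. Set
$$
P_n(\rho):={\rm Prob}(X_1>0,\dots,X_n>0),\qquad P_0:=1 .
$$
This is the fraction of the sphere $S^{n-1}$ covered by a regular simplex with dihedral angle $\arccos(-\rho)$. It was studied by Schl\"afli [S], and in statistics by Ruben [Rb] and Plackett [P]. We consider the following numbers:

\begin{itemize}
\item $\mu_n$, the expected maximum of $n$ independent standard Gaussian variables;
\item $\alpha_n=P_n(-1/n)$, the normalized solid angle at a vertex of the regular Euclidean $n$-simplex;
\item $v_n$, the volume of the regular ideal hyperbolic $n$-simplex.
\end{itemize}

{\bf Example}. With $a=\arcsin\frac13$ one has
$$
\mu_4=\frac{3}{2\sqrt\pi}\Bigl(1+\frac{2a}{\pi}\Bigr),\quad
\mu_5=\frac{5}{4\sqrt\pi}\Bigl(1+\frac{6a}{\pi}\Bigr),\quad
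\alpha_3=\frac18-\frac{3a}{4\pi},\quad
v_4=\frac{10\pi a-\pi^2}{3}.
$$

The known elementary formulas stop at $\mu_5$, $\alpha_4$ and $v_4$; see [BG], [F] for $\mu_n$ and [M] for $v_n$. The function $P_4$ can be written with dilogarithms [Cg]. So one may ask whether there are further elementary formulas and, if not, which polylogarithms are needed.

\medskip
{\bf 2. The answer}. Consider the regularized iterated integrals
\begin{equation}\label{it}
{\rm I}_\gamma(a_0;a_1,\dots,a_n;a_{n+1})=\int_\gamma\frac{dt}{t-a_1}\circ\dots\circ\frac{dt}{t-a_n}
\end{equation}
along paths $\gamma$ from $a_0$ to $a_{n+1}$. The {\it depth} of (\ref{it}) is the number of non-zero entries among $a_1,\dots,a_n$.

Let $E_d\subset\C$ be the field generated over $\Qb$ by $\pi$ and by the integrals of depth $\le d$ with $a_i\in\Qb$. Thus $E_0$ is generated by logarithms of algebraic numbers. The field $E_1$ contains all values of the classical polylogarithms at algebraic points, and $E_d$ contains those of the multiple polylogarithms ${\rm Li}_{n_1,\dots,n_d}$.

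These integrals, as well as $\sqrt\pi\mu_n$, $\alpha_n$ and $v_n$, lift to the field of motivic periods of mixed Tate motives over $\Qb$, see Chapter 3 and the Appendix. We say that a statement holds {\it motivically} if it holds for the lifts, with $E_d$ replaced by the field $\cE_d$ generated by the lifts of its generators.

\begin{theorem}\label{main}
Let $d\ge0$. The following statements hold motivically.

a) $\sqrt\pi\mu_n$ is transcendental over $E_d$ for $n\ge 4d+6$. Those of these numbers with $n$ even are algebraically independent over $E_d$.

b) $\alpha_n$ is transcendental over $E_d$ for $n\ge 4d+5$.

c) $v_n$ is transcendental over $E_d$ for odd $n\ge 4d+3$ and for even $n\ge 4d+6$.
\end{theorem}

The case $d=0$ says that the known elementary formulas are the only ones. The case $d=1$ says that classical polylogarithms do not suffice for $\mu_{10}$, $\alpha_9$ or $v_7$.

Theorem \ref{main} is unconditional. For the real numbers themselves we obtain these statements only under the period conjecture (Conjecture \ref{gpc}). We do not prove any new case of that conjecture.

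The simplicial volume of a closed hyperbolic $n$-manifold $M$ is $\|M\|=\vol(M)/v_n$, see [Gr], [HM].

\begin{corollary}\label{simp}
Assume the period conjecture. Then $\|M\|$ is transcendental for every closed oriented hyperbolic manifold $M$ of dimension $n\ge4$.
\end{corollary}

For $n=4$ this is already a consequence of the formula for $v_4$ and the Gelfond--Schneider theorem.

\medskip
{\bf 3. Schl\"afli's function}. Let $\cF_d$ be the field of germs, at a point $\rho_0\in(0,1)$, generated by the algebraic functions of $\rho$ over $\C$ and by the integrals (\ref{it}) of depth $\le d$ in which the $a_i$ are such functions. (Any given relation involves finitely many functions, and we move $\rho_0$ off their singularities.) The next result involves neither motives nor conjectures.

\begin{theorem}\label{fun}
The function $P_n(\rho)$ is transcendental over $\cF_d$ for $n\ge4d+4$.
\end{theorem}

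{\bf 4. Earlier work and the method}. Goncharov [G2] attached mixed Tate motives to non-Euclidean simplices and identified their coproduct with the Dehn invariant. Volumes in dimension $2m-1$ are multiple polylogarithms of weight $m$, see [BH], [Rd]. Rudenko [Rd] proved that depth $\lfloor m/2\rfloor$ suffices in weight $m\geq 2$. Our lower bounds coincide with this upper bound: each constant turns out to have a leading term of some weight $m$, and we show that it requires depth $\lfloor m/2\rfloor$. A lower bound for a generic simplex would not give this, since the depth can drop at special simplices, as it does at $\alpha_4$.

The tool for bounding depth from below is also due to Goncharov. It comes from his coproduct formula for iterated integrals, and it is the easy direction of his depth conjecture [G1]. We recall it in Chapter 2.

In Chapter 3 we show that the symbol of a regular simplex is a single word, and that for our constants its letters are linearly independent. Theorem \ref{main} is deduced in Chapter 4. Chapter 5 contains the proof of Theorem \ref{fun}.

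\section{Derivations which detect the depth}

We use the notation of the Appendix. Thus $\cH$ is the graded ring of effective motivic periods, $\tau\in\cH_1$ is the lift of $2\pi i$, and $\cA=\cH/\tau\cH$. The graded Lie algebra $\fu=\oplus_{k\ge1}\fu_k$ acts on $\cH$ by derivations.

\medskip
{\bf 1. The ideal $J$}. Put $J:=\oplus_{k\ge2}\fu_k$.

\begin{lemma}\label{depth}
An iterated commutator of $d+1$ elements of $J$ annihilates $\cE_d$.
\end{lemma}

{\bf Proof}. Let $\xi\in\fu_k$ with $k\ge2$. One has ${\rm I}(a;0,\dots,0;b)={\rm I}(a;0;b)^k/k!$, where there are $k$ zeros on the left. This is a product, so the functional $\xi$ vanishes on it. Hence each non-zero term of (\ref{der}) deletes at least one non-zero letter.

It follows that a product of $d+1$ elements of $J$ kills every motivic iterated integral of depth $\le d$. An iterated commutator is a sum of such products. It is also a derivation, and it kills $\tau$ and $\Qb$. So it kills the field $\cE_d$. \qed

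{\bf 2. Block commutators}. Let $\xi_1,\dots,\xi_r$ be homogeneous elements of a positively graded Lie algebra of derivations. Suppose this sequence is cut into $d+1$ consecutive blocks, each of total degree $\ge2$. Form the left-normed commutator of each block, and then the left-normed commutator of the results. We call the outcome $D$ a {\it block commutator with $d+1$ blocks}.

Expanded formally, $D$ is a combination of products of $\xi_1,\dots,\xi_r$ in various orders, and
\begin{equation}\label{coef}
\mbox{$\xi_1\cdots\xi_r$ has coefficient $1$,}\qquad \mbox{$\xi_r\cdots\xi_1$ has coefficient $\pm1$.}
\end{equation}
If the $\xi_i$ lie in $\fu$, then each block gives an element of $J$. So $D\cE_d=0$ by Lemma \ref{depth}.

\medskip
{\bf Example}. For $\xi_i\in\fu_1$, the derivation $[\xi_1,\xi_2]$ kills all logarithms, and $[[\xi_1,\xi_2],[\xi_3,\xi_4]]$ kills all classical polylogarithms.

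\medskip
We will combine this with the Jacobian criterion. Let $D_1,\dots,D_s$ be derivations of a field of characteristic zero which vanish on a subfield $E$. If $\det(D_ix_j)\ne0$, then $x_1,\dots,x_s$ are algebraically independent over $E$.

\section{The motive of a regular simplex}

{\bf 1. Regular simplices}. For $c>1$ or $c<-k$, let $\sigma_k(c)\subset S^k$ be the simplex whose vertices have pairwise scalar products $1/c$. Let $\sigma_k(0)$ be the regular ideal hyperbolic simplex. In all cases the Gram matrix of the vertices is proportional to the matrix with $c$ on the diagonal and $1$ elsewhere.

The Schur complement of a $j\times j$ principal block of this matrix is proportional to the matrix of the same shape with $c+j$ in place of $c$. So a face of $\sigma_k(c)$ with $j\ge2$ vertices is a copy of $\sigma_{j-1}(c)$, and the angle along it is the spherical simplex $\sigma_{k-j}(c+j)$. In particular the dihedral angle has cosine $1/(c+k-1)$. Therefore, for $\rho\neq0$,
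\begin{equation}\label{Pvol}
P_n(\rho)=\vol\,\sigma_{n-1}(c)/\vol\,S^{n-1},\qquad c=2-n-1/\rho .
\end{equation}

For algebraic $c$, let $V_m(c)\in\cH_m$ be the motivic volume of $\sigma_{2m-1}(c)$ given by Theorem \ref{dehn}. Denote its image in $\cA_m$ by $\overline V_m(c)$. By that theorem the components of its coproduct are
\begin{equation}\label{cop}
\Delta_{j,m-j}\overline V_m(c)\ \doteq\ \overline V_j(c)\otimes\overline V_{m-j}(c+2j),\qquad 0<j<m .
\end{equation}
Here $\doteq$ means equality up to a non-zero rational factor. For $c=0$ we truncate the edges by pairwise tangent horoballs, so in (\ref{cop}) one has $\overline V_1(0)=0$.

For an integer $n\ge3$ put
$$
u_n:=e^{i\arccos(1/n)}=\frac{1+\sqrt{1-n^2}}{n}\ \in\ \Qb^*\otimes\Q=\cA_1 .
$$
Then $\overline V_1(\pm n)\doteq u_n$. Call a pair of integers $(m,c)$, $m\geq 1$, {\it positive} if $c\ge3$, and {\it negative} if $c+2m-2\le-3$. Iterating (\ref{cop}), we find that for such a pair the component of the iterated coproduct in $\cA_1^{\otimes m}$ is
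\begin{equation}\label{symb}
\Delta_{1,\dots,1}\overline V_m(c)\ \doteq\ u_{|c|}\otimes u_{|c+2|}\otimes\dots\otimes u_{|c+2m-2|}.
\end{equation}

{\bf 2. The letters are independent}. The first step of the next proof, which separates the angles according to quadratic fields, follows [CRS].

\begin{proposition}\label{ind}
The elements $u_3,u_4,u_5,\dots$ are linearly independent in $\Qb^*\otimes\Q$.
\end{proposition}

{\bf Proof}. The number $u_n$ has norm $1$ in the imaginary quadratic field $\Q(\sqrt{1-n^2})$. So ${\rm Gal}(\Qb/\Q)$ acts on its class by the quadratic character of that field. Eigenspaces for distinct characters are independent. Hence we may fix the field $\Q(\sqrt{-\delta})$, with $\delta$ squarefree.

The integers $n$ belonging to this field are solutions of Pell's equation $n^2-\delta y^2=1$. They are among the numbers $x_k=(\varepsilon^k+\varepsilon^{-k})/2$, $k\ge1$, where $\varepsilon$ is the fundamental solution.

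Since $u_n+u_n^{-1}=2/n$, the number $u_n$ is a unit at a place above a prime $\ell$ if and only if $2/n$ is $\ell$-integral. In particular $u_n$ is not torsion for $n\ge3$. It is therefore enough to find, for each $k\ge2$, an odd prime dividing $x_k$ but none of $x_1,\dots,x_{k-1}$. Indeed, a valuation above this prime shows that $u_{x_k}$ cannot be the last term of a linear relation.

Consider the Lucas sequence $U_j=(\varepsilon^j-\varepsilon^{-j})/(\varepsilon-\varepsilon^{-1})$. It has real roots, with sum $2x_1\geq 4$ and product $1$. By Carmichael's theorem [Ca], for $j\neq 1,2,6$ the number $U_j$ has a prime factor dividing none of $U_1,\dots,U_{j-1}$. We have $U_{2k}=2x_kU_k$. For $k\ne1,3$ take such a prime for $j=2k$. It is odd, because $U_2$ is even. It divides $x_k$, because it does not divide $U_k$. It divides no earlier $x_i$, because $x_i\mid U_{2i}$.

For $k=3$ we have $x_3=x_1(4x_1^2-3)$. The second factor is odd, is at least $13$, and is not divisible by $9$. So it has a prime factor $\ell\ge5$. This prime does not divide $x_1$. It does not divide $x_2$ either, since $4x_1^2-3=2x_2-1$. \qed

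By the proposition we can choose $\partial_n\in\fu_1=\cA_1^\vee$, for $n\ge3$, with $\partial_n(u_{n'})=\delta_{nn'}$.

\begin{theorem}\label{alg}
Let $(m,c)$ be positive or negative, with $m\ge2d+2$. Then there is $D_{m,c}\in\fu_m$ which kills $\cE_d$ and satisfies $D_{m,c}V_m(c)\in\Q^*$.

The elements $V_m(c)$, where $(m,c)$ runs through the positive pairs with $m\ge 2d+2$, are algebraically independent over $\cE_d$. The same is true for the negative pairs.
\end{theorem}

{\bf Proof}. Since $m\ge2d+2$, we can form a block commutator $D_{m,c}$ of $\partial_{|c|},\partial_{|c+2|},\dots,\partial_{|c+2m-2|}$ with $d+1$ blocks. It kills $\cE_d$. The $m$ indices are distinct. So by (\ref{pair}) and (\ref{symb}), exactly one ordering of these derivations is non-zero on $V_m(c)$. By (\ref{coef}) it occurs in $D_{m,c}$. This gives the first claim.

Let $(m',c')$ be another pair of the same sign. If $m'<m$, then $D_{m,c}V_{m'}(c')=0$ for reasons of weight. If $m'=m$, it vanishes because the two words (\ref{symb}) have different sets of letters. So for any finite set of pairs, ordered by $m$, the Jacobian matrix is triangular with non-zero diagonal. \qed

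\section{The three sequences of constants}

By (\ref{Pvol}), for algebraic $\rho\neq 0$ in the range $-1/(2j-1)<\rho<1$, the number $P_{2j}(\rho)$ is the period of a non-zero algebraic multiple of $\tau^{-j}V_j(2-2j-1/\rho)$. We take this element as its lift. The lifts of the other numbers are then given by the linear relations below. In these relations dots stand for rational combinations of $P_{2j}(\rho)$ with smaller $j$ and the same $\rho$.

An element of $\fu_m$ kills the lift of $P_{2j}(\rho)$ when $j<m$. So Theorem \ref{alg} has the following consequence.

\begin{lemma}\label{lead}
Let $q\in\Q^*$. Suppose that $(m,\,2-2m-1/\rho)$ is a positive or negative pair and $m\ge2d+2$. Then the lift of $qP_{2m}(\rho)+\cdots$ is transcendental over $\cE_d$.
\end{lemma}

Inclusion--exclusion and the symmetry $X\mapsto-X$ give
\begin{equation}\label{ie}
P_n(\rho)=\sum_{j=0}^n(-1)^j\binom nj P_j(\rho).
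\end{equation}
By induction on $m$ it follows that
\begin{equation}\label{odd}
P_{2m+1}(\rho)=\frac{2m+1}{2}P_{2m}(\rho)+\cdots .
\end{equation}

{\bf 1. Gaussian maxima}. Let $\varphi$ and $\Phi$ be the Gaussian density and distribution function. Integrating by parts, we get
$$
\mu_n=n\int x\varphi\,\Phi^{n-1}dx=n(n-1)\int\varphi^2\,\Phi^{n-2}dx
=\frac{n(n-1)}{2\sqrt\pi}\,P_{n-2}(1/3).
$$
For the last step, note that $2\sqrt\pi\varphi^2$ is the density of a Gaussian variable $Z$ of variance $1/2$. If $Y_1,\dots,Y_{n-2}$ are standard Gaussian variables, independent of $Z$ and of each other, then the $Z-Y_i$ have correlations $1/3$.

By (\ref{odd}), $\sqrt\pi\mu_n=qP_{2m}(1/3)+\cdots$ with $q\neq0$ and $m=\lfloor (n-2)/2\rfloor$. The pair $(m,-2m-1)$ is negative, and $m\ge2d+2$ means $n\ge4d+6$. For even $n$ there are no lower terms. So Lemma \ref{lead} and Theorem \ref{alg} give Theorem \ref{main}a).

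\medskip
{\bf 2. Solid angles}. Let $\rho=-1/n$. If $n=2m+1$, then $\alpha_n=\frac n2P_{2m}(\rho)+\cdots$ by (\ref{odd}), and the pair is $(m,3)$.

Let $n=2m+2$. Any $n+1$ standard variables with correlations $-1/n$ have sum zero, so $P_{n+1}(\rho)=0$. Applying (\ref{ie}) to $n+1$ variables, and then (\ref{odd}), we get
$$
\alpha_n=\frac n2P_{n-1}(\rho)-\frac{n(n-1)}6P_{n-2}(\rho)+\cdots=\frac{n(n-1)}{12}P_{2m}(\rho)+\cdots .
$$
The pair is $(m,4)$. In both cases $m\ge2d+2$ means $n\ge4d+5$. This gives Theorem \ref{main}b).

\medskip
{\bf 3. Ideal simplices of even dimension}. Let $n=2m+2$ and $\rho=-1/(n-1)$. The simplex $\sigma_n(0)$ has $\binom{n+1}{j}$ faces of codimension $j$. The normalized angle along such a face is $P_j(\rho)$ for $j<n$, and it is zero at the vertices. The Gauss--Bonnet formula and (\ref{odd}) give
\begin{equation}\label{gb}
\frac{2(-1)^{n/2}v_n}{\vol\,S^n}=\sum_{j=0}^{n-1}(-1)^j\binom{n+1}{j}P_j(\rho)
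=-\frac{(n+1)n(n-1)}{12}P_{2m}(\rho)+\cdots .
\end{equation}
The pair is $(m,3)$, and $\vol\,S^n\in\Q\pi^{n/2}$. Lemma \ref{lead} applies when $n\ge4d+6$.

\medskip
{\bf 4. Ideal simplices of odd dimension}. Let $n=2m-1$ with $m\ge2$. The lift of $v_n$ is a non-zero algebraic multiple of $V_m(0)$. Here $\Delta_{1,\dots,1}\overline V_m(0)=0$, so we need a derivation of degree two.

By (\ref{cop}) the element $\overline V_2(0)$ is primitive. It is non-zero, since its Borel regulator is a non-zero multiple of $v_3$, see [G2]. In a commutative connected Hopf algebra over $\Q$, a non-zero primitive element is not a sum of products. So there is $\eta\in\fu_2$ with $\eta(\overline V_2(0))=1$.

Suppose that $m\ge2d+2$, that is, $n\ge4d+3$. Then we can form a block commutator $D$ of
$$
\eta,\ \partial_4,\ \partial_6,\ \dots,\ \partial_{2m-2}
$$
with $d+1$ blocks. We evaluate its monomials on $V_m(0)$ using (\ref{pair}). Since $\Delta_{1,m-1}\overline V_m(0)=0$, only monomials beginning with $\eta$ contribute. For $m>2$ we have $\Delta_{2,m-2}\overline V_m(0)\doteq\overline V_2(0)\otimes\overline V_{m-2}(4)$. So by (\ref{symb}) the only monomial which contributes is $\eta\,\partial_4\cdots\partial_{2m-2}$, and its contribution is non-zero. Hence $DV_m(0)\ne0$, while $D\cE_d=0$. This finishes the proof of Theorem \ref{main}. \qed

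{\bf 5. Proof of Corollary \ref{simp}}. Under the period conjecture it suffices to show that the lift of $\vol(M)/v_n$ does not lie in $\Qb$.

If $n$ is even, then $\vol(M)\in\Q^*\pi^{n/2}$. The lift of (\ref{gb}) is not in $\Qb$, since by (\ref{symb}) it is not killed by $\partial_3\partial_5\cdots\partial_{n-1}$.

Let $n=2m-1\ge5$. By Theorem \ref{dehn}c), $\vol(M)$ has a lift whose image in $\cA\otimes\Qb$ is primitive. On the other hand $\Delta_{2,m-2}\overline V_m(0)\ne0$. So the two lifts are not proportional. \qed

\section{Schl\"afli's function}

In this chapter the Lie algebra $\fu$ is replaced by derivations of an algebra of iterated integrals on a curve.

\medskip
{\bf 1. The derivations}. Let $X$ be a smooth affine complex curve with a base point $x_0$. Let $\Omega$ be the $\C$-span of the forms $d\log f$, $f\in{\cal O}(X)^*$. A non-zero form in $\Omega$ has a non-zero residue, so it is not exact. Hence, by Chen's theorem ([Ch], see also [DDMS]), the iterated integrals from $x_0$ of the words in a basis of $\Omega$ are linearly independent over $\C(X)$. Their $\C$-span $R$ is a shuffle algebra.

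For $\xi\in\Omega^\vee$, let $\partial_\xi$ be the operator which contracts the innermost form of a word with $\xi$. It is a derivation of $R$. We extend it to the field $\C(X)(R)$ by letting it kill $\C(X)$, and we give it degree $1$.

\begin{lemma}\label{depthf}
Let $F$ be an integral {\rm(\ref{it})} of depth $\le d$ with $a_i\in\C(X)$. Suppose that each $a_i$ and each $a_i-a_j$ is either zero or a unit on $X$. Then $F\in R$, and $F$ is killed by every block commutator of the $\partial_\xi$ with $d+1$ blocks.
\end{lemma}

{\bf Proof}. We use the differential equation ([G3], with the convention $d\log0=0$)
$$
d\,{\rm I}(a_0;a_1,\dots,a_n;a_{n+1})=\sum_{i=1}^n{\rm I}(a_0;\dots,\widehat a_i,\dots;a_{n+1})
\bigl(d\log(a_{i+1}-a_i)-d\log(a_{i-1}-a_i)\bigr).
$$
Choose a subsequence $b_1,\dots,b_e$ of the non-zero letters of $F$, and put $b_0=a_0$, $b_{e+1}=a_{n+1}$. Insert $n_j$ zeros between $b_j$ and $b_{j+1}$, where $\sum n_j\le n$. Arrange the integrals obtained from all such choices into a column ${\bf F}$. Then $d{\bf F}=A{\bf F}$, where $A$ is a nilpotent matrix with entries in $\Omega$.

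The matrix $A$ is block triangular with respect to $e=0,\dots,d$. Its diagonal part preserves the chosen subsequence, and on it equals
$$
\sum_{j=0}^e N_j\,(d\log b_{j+1}-d\log b_j),
$$
where $N_j$ lowers $n_j$ by one. The matrices $N_j$ commute with each other.

Let $Y=1+\int A+\int A\int A+\cdots$. Then ${\bf F}=Y{\bf F}(x_0)$, so $F\in R$. Moreover $\partial_\xi Y=Y\xi(A)$. Thus a commutator of at least two of the $\partial_\xi$ multiplies $Y$ on the right by a constant matrix which is strictly block triangular. A product of $d+1$ such matrices is zero. \qed

{\bf 2. Proof of Theorem \ref{fun}}. Schl\"afli's differential equation ([S], [P]) reads
\begin{equation}\label{sch}
dP_n(\rho)=\frac1{2\pi}\binom n2P_{n-2}\Bigl(\frac{\rho}{1+2\rho}\Bigr)\,d\arcsin\rho .
\end{equation}
Put $s=1/\rho$ and $m=\lfloor n/2\rfloor$, so that $m\ge2d+2$. For $0\le j<m$ set
$$
\omega_j:=d\arcsin\frac1{s+2j}=-\frac{ds}{(s+2j)\sqrt{(s+2j)^2-1}} .
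$$
Suppose that $P_n$ is algebraic over $\cF_d$. The relation involves finitely many algebraic functions and finitely many integrals. Choose a curve $X$ over the $s$-line such that these algebraic functions lie in $\C(X)$, Lemma \ref{depthf} applies to these integrals, and $\omega_j\in\Omega$. The last condition can be met because $\omega_j$ is a constant multiple of $d\log$ of an algebraic function.

On the compactification of $X$ the form $\omega_j$ has poles exactly above $s=-2j$. So the $\omega_j$ are linearly independent, and there are $\xi_j\in\Omega^\vee$ with $\xi_i(\omega_j)=\delta_{ij}$.

Iterating (\ref{sch}), we see that $P_n$ is a non-zero constant times
$$
\int\omega_0\int\omega_1\cdots\int\omega_{m-1},
$$
plus a $\C$-linear combination of shorter iterated integrals. Let $D$ be a block commutator of $\partial_{\xi_0},\dots,\partial_{\xi_{m-1}}$ with $d+1$ blocks. By (\ref{coef}), $DP_n$ is a non-zero constant. By Lemma \ref{depthf}, $D$ kills the field over which $P_n$ was supposed to be algebraic. This contradicts the Jacobian criterion. \qed

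\section{Appendix. Motivic periods and motivic volumes}

Here we state the results on motives used in Chapters 2--4.

\medskip
{\bf 1. Motivic periods} ([DG], [B1], [B3]). Fix $\Qb\subset\C$. The fundamental Hopf algebra $\cA=\oplus_{m\geq 0}\cA_m$ of the category of mixed Tate motives over $\Qb$ is commutative and connected, with $\cA_1=\Qb^*\otimes\Q$. The ring $\cH=\oplus_{m\geq 0}\cH_m$ of effective motivic periods is non-canonically isomorphic to $\cA[\tau]$, and $\cH/\tau\cH=\cA$. In particular it is a polynomial ring over $\Q$.

There is a coaction $\Delta:\cH\to\cH\otimes\cA$ which lifts the coproduct and satisfies $\Delta\tau=\tau\otimes1$. There is also a period homomorphism $\cH\to\C$ with $\tau\mapsto2\pi i$. By the field of motivic periods we mean the fraction field of $\cH\otimes\Qb$. For mixed Tate motives, Grothendieck's period conjecture is the following statement.

\begin{conjecture}\label{gpc}
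The period map $\cH\otimes\Qb\to\C$ is injective.
\end{conjecture}

Let $\fu_k$ be the space of linear forms on $\cA_k$ which vanish on products. An element $\xi\in\fu_k$ acts on $\cH$ by the derivation $({\rm id}\otimes\xi)\Delta$, which lowers the weight by $k$. These derivations form a graded Lie algebra. If $x\in\cH_m$ has image $\overline x\in\cA_m$, and $\xi_i\in\fu_{k_i}$ with $\sum k_i=m$, then
\begin{equation}\label{pair}
\xi_1\cdots\xi_r\,x=\langle\xi_1\otimes\dots\otimes\xi_r,\ \Delta_{k_1,\dots,k_r}\overline x\rangle .
\end{equation}

For $a_i\in\Qb$ and algebraic tangent vectors at the end points, the integral (\ref{it}) lifts to $\cH_n$. Goncharov's coproduct formula ([G1], Theorem 1.2; see [B1], [B3] for the coaction on $\cH$) gives, for $\xi\in\fu_k$,
\begin{equation}\label{der}
\begin{split}
\xi\,{\rm I}_\gamma(a_0;a_1,\dots,a_n;a_{n+1})=\sum_{p=0}^{n-k}\ &\xi\bigl(\,\overline{\rm I}(a_p;a_{p+1},\dots,a_{p+k};a_{p+k+1})\bigr)\\
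&\times{\rm I}_\gamma(a_0;a_1,\dots,a_p,a_{p+k+1},\dots,a_n;a_{n+1}).
\end{split}
\end{equation}

{\bf 2. Motivic volumes}. A non-Euclidean simplex $\sigma$ of dimension $2m-1$ determines a quadric $Q$ and a union $L$ of $2m$ hyperplanes in ${\mathbb P}^{2m-1}$. Its volume is a period of the motive $H^{2m-1}({\mathbb P}^{2m-1}-Q,\,L-Q)$. The next theorem is due to Goncharov [G2]; for ideal vertices see also [Sa] and [B2].

\begin{theorem}\label{dehn}
Let $\sigma$ be a spherical or hyperbolic simplex of dimension $2m-1$ with algebraic vertices. Ideal vertices are allowed if $m\ge2$.

a) The above motive defines an element $V(\sigma)\in\cH_m$ whose period is a non-zero algebraic multiple of $\vol(\sigma)$. Its image $\overline V(\sigma)\in\cA_m$ depends only on the congruence class of $\sigma$. For a circular arc of length $\theta$, the image is a non-zero rational multiple of $e^{i\theta}\in\Qb^*\otimes\Q$.

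b) The coproduct is the Dehn invariant. That is, for $0<j<m$,
$$
\Delta_{j,m-j}\overline V(\sigma)\ \doteq\ \sum_{\dim F=2j-1}\overline V(F)\otimes\overline V(\angle F),
$$
where $F$ runs through the faces of $\sigma$, and the spherical simplex $\angle F$ is the angle of $\sigma$ along $F$. Infinite edges are truncated by algebraic horoballs centered at the ideal vertices.

c) The volume of a closed oriented hyperbolic $(2m-1)$-manifold is, up to a non-zero algebraic factor, the period of an element of $\cH_m$ whose image in $\cA$ is primitive.
\end{theorem}

The order of the two factors in b) depends on conventions. By (\ref{coef}), reversing it does not affect any of our arguments.

\vskip 3mm\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[BH]}] B\"ohm J., Hertel E.: {\it Polyedergeometrie in $n$-dimensionalen R\"aumen konstanter Kr\"ummung}. Birkh\"auser, 1981.
\item[{[BG]}] Bose R.C., Gupta S.S.: {\it Moments of order statistics from a normal population}. Biometrika 46 (1959).
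\item[{[B1]}] Brown F.: {\it Mixed Tate motives over $\mathbb Z$}. Ann. of Math. 175 (2012).
\item[{[B2]}] Brown F.: {\it Dedekind zeta motives for totally real number fields}. Invent. Math. 194 (2013).
\item[{[B3]}] Brown F.: {\it Notes on motivic periods}. Commun. Number Theory Phys. 11 (2017).
\item[{[Ca]}] Carmichael R.D.: {\it On the numerical factors of the arithmetic forms $\alpha^n\pm\beta^n$}. Ann. of Math. 15 (1913).
\item[{[Ch]}] Chen K.T.: {\it Iterated path integrals}. Bull. Amer. Math. Soc. 83 (1977).
\item[{[Cg]}] Cheng M.C.: {\it The orthant probabilities of four Gaussian variates}. Ann. Math. Statist. 40 (1969).
\item[{[CRS]}] Conway J.H., Radin C., Sadun L.: {\it On angles whose squared trigonometric functions are rational}. Discrete Comput. Geom. 22 (1999).
\item[{[DG]}] Deligne P., Goncharov A.B.: {\it Groupes fondamentaux motiviques de Tate mixte}. Ann. Sci. ENS 38 (2005).
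\item[{[DDMS]}] Deneufch\^atel M., Duchamp G.H.E., Hoang Ngoc Minh V., Solomon A.I.: {\it Independence of hyperlogarithms over function fields via algebraic combinatorics}. Lecture Notes in Comput. Sci. 6742 (2011).
\item[{[F]}] Finch S.R.: {\it Mean width of a regular simplex}. arXiv:1111.4976.
\item[{[G1]}] Goncharov A.B.: {\it Galois symmetries of fundamental groupoids and noncommutative geometry}. Duke Math. J. 128 (2005).
\item[{[G2]}] Goncharov A.B.: {\it Volumes of hyperbolic manifolds and mixed Tate motives}. J. Amer. Math. Soc. 12 (1999).
\item[{[G3]}] Goncharov A.B.: {\it Multiple polylogarithms and mixed Tate motives}. arXiv:math/0103059.
\item[{[Gr]}] Gromov M.: {\it Volume and bounded cohomology}. Publ. Math. IH\'ES 56 (1982).
\item[{[HM]}] Haagerup U., Munkholm H.J.: {\it Simplices of maximal volume in hyperbolic $n$-space}. Acta Math. 147 (1981).
\item[{[M]}] Milnor J.: {\it How to compute volume in hyperbolic space}. Collected Papers, vol. 1. Publish or Perish, 1994.
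\item[{[P]}] Plackett R.L.: {\it A reduction formula for normal multivariate integrals}. Biometrika 41 (1954).
\item[{[Rb]}] Ruben H.: {\it On the moments of order statistics in samples from normal populations}. Biometrika 41 (1954).
\item[{[Rd]}] Rudenko D.: {\it On the Goncharov depth conjecture and a formula for volumes of orthoschemes}. J. Amer. Math. Soc. 36 (2023).
\item[{[Sa]}] Sah C.-H.: {\it Scissors congruences, I. The Gauss--Bonnet map}. Math. Scand. 49 (1981).
\item[{[S]}] Schl\"afli L.: {\it Theorie der vielfachen Kontinuit\"at}. Gesammelte mathematische Abhandlungen, Band I. Birkh\"auser, 1950.
\end{itemize}

\end{document}
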